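\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ZF}{{\cal Z}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\Large\bf Zero Free Strips and Sharp Normal Tail Bounds with Application to Sampling Without Replacement}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $W$ be a random variable with mean $\mu$ and Cram\'er transform $I$, and let $r(x)=\sgn(x-\mu)\sqrt{2I(x)}$. Suppose that $Ee^{\lambda W}$ has no zeros in the strip $|\Im\lambda|<\pi/h$ and obeys a growth condition which is automatic for bounded $W$. We prove that for every real $x$,
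$$\Phi(r(x-h))\le P(W<x)\le P(W\le x)\le\Phi(r(x+h)).$$
There is no error term, and the shift $h$ cannot be reduced. This extends the Zubkov--Serov inequality from the binomial to all such laws. It also turns the central limit theorem of Michelen and Sahasrabudhe for zero free sectors into a sharp inequality covering all deviations. When the third central moment vanishes, Tusn\'ady's inequality follows with its original constants. The results apply to simple random sampling from an arbitrary real population, and to every strongly Rayleigh design, with $h$ the range of the population.
\end{abstract}

\section{Introduction}

Normal approximation is most often used to estimate tail probabilities, and it is in the tails that the usual error bounds say least. Goldstein and Reinert [\ref{GR}] introduced the zero bias transform $W^*$ of a mean zero variable $W$, defined by $EWf(W)=\sigma^2Ef'(W^*)$. With it they showed that the sum of a simple random sample of size $n$ is normal to order $1/n$ on smooth test functions when its third moment vanishes. As they point out, statistical applications call for non-smooth functions, for which a lattice forces an error of order $n^{-1/2}$. Stein's method has since given Berry--Esseen bounds [\ref{G}] and moderate deviation theorems [\ref{CFS}] for such sums. We show here that for a large class of variables, once the normal is put on the right scale, a displacement by one lattice step accounts for the entire error. This holds at every point of the line, whether or not the variable lies on a lattice.

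Let $W$ have mean $\mu$, variance $\sigma^2>0$ and an everywhere finite moment generating function $M(\lambda)=Ee^{\lambda W}$. Put $K=\log M$ and
$$
I(x)=\sup_{t\in{\bf R}}\{tx-K(t)\},\qquad r(x)=\sgn(x-\mu)\sqrt{2I(x)}\in[-\infty,\infty].
$$
Throughout, $Z$ is standard normal with distribution function $\Phi$ and density $\varphi$. For normal $W$ one has $P(W\le x)=\Phi(r(x))$. For binomial $W$, Zubkov and Serov [\ref{ZS}], completing work of Alfers and Dinges [\ref{AD}], proved that
\begin{equation}\label{zs}
\Phi(r(k))\le P(W\le k)\le\Phi(r(k+1))
\end{equation}
for integers $k$. Harremo\"es [\ref{H}] has related results for several other classical exponential families. These proofs rest on explicit formulas for the laws concerned. We will need only information on the complex zeros of $M$.

\begin{definition}\label{def}
For $h>0$, we write $W\in\ZF(h)$ if $W$ is nonconstant, $M$ is entire with no zeros in the strip $|\Im\lambda|<\pi/h$, and $K(t)=O(e^{h|t|})$ as $t\to\pm\infty$.
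\end{definition}

Our main result, Theorem \ref{main}, is that every $W\in\ZF(h)$ satisfies
\begin{equation}\label{sandwich}
\Phi(r(x-h))\le P(W<x)\le P(W\le x)\le\Phi(r(x+h))\quad\mbox{for all real }x,
\end{equation}
and that no smaller shift will do. Thus the Chernoff bound $e^{-I(x)}$ may be replaced by a normal tail, and may also be reversed, at the price of moving $x$ by $h$. For integer valued $W\in\ZF(1)$, (\ref{sandwich}) gives (\ref{zs}).

The growth condition holds whenever $W$ is bounded, and $\ZF(h)$ is closed under translation, change of sign and independent sums. It contains every nonconstant variable with values in an interval of length $h$, since $e^{\lambda W}$ then lies in an open half plane bounded by a line through $0$. Our main interest is in its dependent members. A variable on $\{0,\ldots,n\}$ whose generating polynomial has no zeros in the sector $|\arg z|<\delta$ lies in $\ZF(\pi/\delta)$; an example is the number of up spins in an Ising ferromagnet whose Lee--Yang zeros avoid an arc about $1$. Sample sums from a finite population of range $h$ lie in $\ZF(h)$ as well.

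The closest earlier work on zero free regions is that of Michelen and Sahasrabudhe [\ref{MS}]. For polynomials with a zero free sector they bound the Kolmogorov distance to the normal by $C/(\delta\sigma)$, with $C=2^{3257}$. Eremenko and Fryntov [\ref{EF}] gave a short proof, with an unspecified constant, that also covers non-lattice laws. Such a bound, with $C=2.24$, is one consequence of (\ref{sandwich}). Another is that Tusn\'ady's inequality for the symmetric binomial (see [\ref{BM}]) holds unchanged for every member of $\ZF(1)$ with vanishing third central moment. For independent bounded summands, Talagrand [\ref{T}] supplied the factor missing from the exponential bounds, up to unspecified constants. For simple random sampling, the tail approximations of Robinson [\ref{R}] and of Hu, Robinson and Wang [\ref{HRW}] carry error terms and hold over restricted ranges of $x$. On the other hand, the errors in [\ref{GR}] and [\ref{HRW}] depend on moments of the population, while ours depend on its range.

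The proof compares $P(W\ge y)$ with the value that the inversion formula would give if $W-y$ lay on a lattice. We start from the reflection argument of [\ref{MS}] and [\ref{EF}], which we use across the full width of the strip, so that it controls $M$ up to twice that width. We apply it to a majorant of the kind constructed by Beurling and by Graham and Vaaler [\ref{GV}]. The main new step is the construction of a contour along which the resulting error has a single sign. The lattice expression is then compared with the normal tail by means of the change of variable of Lugannani and Rice [\ref{LR}], and the remainder there also turns out to have a single sign.

Section 2 develops the properties of $\ZF(h)$ and proves the comparison with the lattice formula. Section 3 contains the proof of (\ref{sandwich}) and bounds involving only $\sigma$ and $h$. Section 4 treats sampling from a finite population.

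\section{Laws with a Zero Free Strip}

For $W\in\ZF(h)$, let $K$ denote the analytic logarithm of $M$ on $|\Im\lambda|<\pi/h$ which is real on the real axis. We begin with its basic properties.

\begin{lemma}\label{basic}
Let $W\in\ZF(h)$.
\begin{enumerate}
\item If $0<\alpha<\pi/h$, then $|M(\lambda-2i\alpha)|\le|M(\lambda)|$ for $0\le\Im\lambda\le\alpha$.
\item $\Im K'(\lambda)>0$ for $0<\Im\lambda<\pi/h$.
\item For each real $t$ there is a probability measure $\nu_t$ on $[0,1]$ such that, for $|\Im\lambda|<\pi/h$,
\begin{equation}\label{rep}
K'(t+\lambda)-K'(t)=\frac{K''(t)}{h}\int_0^1\frac{e^{h\lambda}-1}{1-p+pe^{h\lambda}}\,d\nu_t(p).
\end{equation}
\end{enumerate}
\end{lemma}

\pf
\begin{enumerate}
\item The function $\omega(\lambda)=M(\lambda-2i\alpha)/M(\lambda)$ is analytic on $0\le\Im\lambda\le\alpha$. On the real axis $|\omega|\le1$, because $|M(\lambda)|\le M(\Re\lambda)$. On $\Im\lambda=\alpha$ we have $|\omega|=1$ by conjugation. Apply the Borel--Carath\'eodory inequality on discs with real centres and a fixed radius in $(\alpha,\pi/h)$. Since $\Re K(\lambda)\le K(\Re\lambda)$, it gives $|K(\lambda)|=O(e^{h|\Re\lambda|})$ on $0\le\Im\lambda\le\alpha$. Hence $\log|\omega|\le Ce^{h|\Re\lambda|}$ there. As $h<\pi/\alpha$, the Phragm\'en--Lindel\"of theorem gives $|\omega|\le1$.

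\item By part 1, $|M(t+i(2\alpha-\theta))|\le|M(t+i\theta)|$ for $0\le\theta\le\alpha$. Letting $\theta\uparrow\alpha$ shows that $\partial_\theta\Re K(t+i\theta)=-\Im K'(t+i\theta)$ is at most zero at $\theta=\alpha$. So $\Im K'$ is nonnegative and harmonic on the upper half of the strip. It is positive there because $K'$ is not constant.

\item Robertson's theorem [\ref{Rob}] states that if $f(z)=z+\cdots$ is analytic on the unit disc and $\Im f(z)$ has the sign of $\Im z$, then $f(z)=\int z(1-2xz+z^2)^{-1}d\nu(x)$ for a probability measure $\nu$ on $[-1,1]$. The map $z=\tanh(h\lambda/4)$ takes the strip onto the disc, and by part 2 the theorem applies to $f(z)=h\{K'(t+\lambda)-K'(t)\}/(4K''(t))$. Setting $p=(1-x)/2$ gives (\ref{rep}). \qed
\end{enumerate}

Part 3 has an interpretation in terms of zero biasing. If $\mu=0$, then $Ee^{\lambda W^*}/Ee^{\lambda W}=K'(\lambda)/(\sigma^2\lambda)$. By (\ref{rep}), this ratio is an average of the same ratios for two point variables of span $h$, with their limits at $p=0,1$ included. This is just what the construction of $W^*$ in [\ref{GR}] would give if $W$ were a sum of independent variables of that kind. It suggests that the inversion formula for lattice variables should remain nearly correct for $W$.

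To make this precise we fix the lattice to be the integers, and assume for the rest of this section that $W\in\ZF(h)$ with $h<1$. Then $K$ is analytic on a neighbourhood of
$$D=\{\lambda:0\le\Im\lambda\le\pi\}.$$
Let $w_-$ and $w_+$ be the essential infimum and supremum of $W$, which may be infinite.

\begin{lemma}\label{path}
For $0\le\theta\le\pi$, let $J(t,\theta)=\int_0^1\Re K'(t+is\theta)\,ds$, so that $\Im K(t+i\theta)=\theta J(t,\theta)$.
\begin{enumerate}
\item $\partial_tJ>0$, and $J(t,\theta)\to w_\pm$ as $t\to\pm\infty$.
\item If $w_-<0<w_+$, the equation $J(t(\theta),\theta)=0$ defines a smooth path $\gamma(\theta)=t(\theta)+i\theta$, $0\le\theta\le\pi$, along which $K$ is real and strictly decreasing.
\item If $w_-<0<w_+$, then $|M|$ is bounded away from zero on the set ${\cal R}=\{\lambda\in D:|\Im K(\lambda)|\le\pi\}$.
\end{enumerate}
\end{lemma}

\pf For $\lambda=i\theta$ the integrand in (\ref{rep}) has imaginary part $\sin(h\theta)/|1-p+pe^{ih\theta}|^2$, and $\cos(h\pi/2)\le|1-p+pe^{ih\theta}|\le1$. So there is $C=C(h)$ such that, for $0\le\theta\le\pi$,
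\begin{equation}\label{harnack}
C^{-1}\theta K''(t)\le\Im K'(t+i\theta)\le|K'(t+i\theta)-K'(t)|\le C\theta K''(t).
\end{equation}
Differentiating (\ref{rep}) twice at $\lambda=0$ gives $|K'''(t)|\le K''(t)$.
\begin{enumerate}
\item By (\ref{harnack}), $\partial_tJ\ge K''(t)/C>0$. Recall that $K'(t)\to w_+$ as $t\to\infty$. If $w_+=\infty$, it follows that $J\to\infty$. If $w_+<\infty$, then $K''$, and hence $K'''$, is integrable at $+\infty$. Thus $K''(t)\to0$, and (\ref{harnack}) gives $J-K'(t)\to0$. The limit at $-\infty$ is treated in the same way.

\item Part 1 and the implicit function theorem give the path. The derivative $k=(K\circ\gamma)'$ is real, and for $\theta>0$ we have $1=\Im\gamma'=k\,\Im(1/K'(\gamma))$. Since $\Im(1/K')<0$, we get $k<0$.

\item For $t+i\theta\in{\cal R}$,
$$
\pi\ge\Big|\int_{t(\theta)}^t\Im K'(s+i\theta)\,ds\Big|\ge\frac{\theta}{C}\Big|\int_{t(\theta)}^tK''(s)\,ds\Big|\ge\frac{\theta}{C}\{K''(t)-K''(t(\theta))\}.
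$$
So $\theta K''(t)$ is bounded on ${\cal R}$, and by (\ref{harnack}) so is
$$K(t)-\Re K(t+i\theta)=\int_0^\theta\Im K'(t+is)\,ds.$$
Finally $K(t)\ge K(t(0))$, as $K'(t(0))=0$. \qed
\end{enumerate}

The next lemma provides a coordinate in which $M(\lambda)\,d\lambda$ becomes $d\zeta$.

\begin{lemma}\label{lift}
Suppose $w_-<0<w_+$. Let $\eta(\lambda)=\int_{\gamma(0)}^\lambda M$, $\zeta_*=\eta(\gamma(\pi))$ and $H=\Im\zeta_*$. Then $H>0$, and there is a continuous map $\Lambda:\{0\le\Im\zeta\le H\}\to D$ such that $\eta(\Lambda(\zeta))=\zeta$ and $\Lambda(\zeta_*)=\gamma(\pi)$. Moreover, $\Lambda(\zeta)$ is real if and only if $\zeta$ is real, and $\Re\Lambda(\zeta)\to\pm\infty$ uniformly as $\Re\zeta\to\pm\infty$.
\end{lemma}

\pf Since $M>0$ on $\gamma$, the function $\Im\eta(\gamma(\theta))=\int_0^\theta M(\gamma(u))\,du$ increases strictly from $0$ to $H$. For $s\in[0,H]$ let $\gamma_s$ be the point of $\gamma$ where it equals $s$. Solve
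$$
\frac{d\lambda}{d\xi}=\frac1{M(\lambda)},\qquad\lambda=\gamma_s\mbox{ at }\xi=\Re\eta(\gamma_s).
$$
Along the solution $\eta(\lambda)=\xi+is$. For $s=0$ the solution is real. For $s>0$ it never meets the real axis, where $\eta$ is real, and
$$
\frac{d}{d\xi}\Im\lambda=-\frac{\sin\Im K(\lambda)}{|M(\lambda)|},\qquad
\frac{d}{d\xi}\Im K(\lambda)=\Im\frac{K'(\lambda)}{M(\lambda)}.
$$
By part 2 of Lemma \ref{basic}, the second derivative displayed is positive where $\Im K=0$ and negative where $\Im K=\pm\pi$. Hence $\Im K$ stays in $(0,\pi)$ as $\xi$ increases from its initial value, and in $(-\pi,0)$ as $\xi$ decreases. In both directions $\Im\lambda$ decreases. The solution therefore stays in ${\cal R}$, where $1/M$ is bounded, and so it exists for all real $\xi$. Call its value $\Lambda(\xi+is)$.

Continuity of $\Lambda$ follows from continuous dependence on initial data. Since $\eta$ is bounded on bounded sets, $|\Re\Lambda(\xi+is)|\to\infty$ uniformly in $s$ as $|\xi|\to\infty$. By continuity in $s$, the sign for large $|\xi|$ is that for $s=0$, which is the sign of $\xi$. \qed

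As $\eta'\ne0$, the map $\Lambda$ agrees near each point with a local inverse of $\eta$. It is therefore analytic up to the boundary.

We now introduce the lattice inversion kernel. For real $t$ and $w$ let
\begin{equation}\label{gdef}
g_t(w)=\frac1\pi\Im\int_1^{t+i\pi}\frac{e^{\lambda w}}{1-e^{-\lambda}}\,d\lambda,
\end{equation}
along any path in $D\setminus\{0\}$. Pushing the path to $-\infty$ over the pole at $0$, or to $+\infty$, gives
\begin{equation}\label{gform}
\begin{aligned}
g_t(w)&=1+\frac{\sin\pi w}{\pi}\int_{-\infty}^t\frac{e^{sw}}{1+e^{-s}}\,ds&&(w>-1),\\
g_t(w)&=-\frac{\sin\pi w}{\pi}\int_t^\infty\frac{e^{sw}}{1+e^{-s}}\,ds&&(w<0).
\end{aligned}
\end{equation}
In particular $g_t(w)={\bf 1}(w\ge0)$ at the integers, and for all $w$,
\begin{equation}\label{gprop}
g_t(w)+g_{-t}(-1-w)=1,\qquad\partial_tg_t(w)=\frac{e^{tw}\sin\pi w}{\pi(1+e^{-t})}.
\end{equation}

Let $\beta(\lambda)=\lambda/(1-e^{-\lambda})$. From $1/\beta(\lambda)=\int_0^1e^{-s\lambda}ds$ we see that $\beta'>0$ on the real axis and that $\Im\beta>0$ on the rest of $D$. Uniformly on $D$, $\beta\to0$ as $\Re\lambda\to-\infty$, and $\Re\beta\to\infty$ as $\Re\lambda\to\infty$. The following majorant is Beurling's function when $u=0$, and in general is an exponentially weighted version of it, as in [\ref{GV}].

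\begin{lemma}\label{major}
For all real $t,u$ and $w$,
$$
{\bf 1}(w\ge0)\le g_t(w)-\frac1{2\pi^2}\Re\int_u^{t+i\pi}\big(e^{\lambda w}-e^{(\lambda-2\pi i)w}\big)\big(\beta(u)-\beta(\lambda)\big)\,d\lambda,
$$
the integral being taken along any path in $D$.
\end{lemma}

\pf At $\lambda=t+i\pi$ the integrand equals
$$2ie^{tw}\sin(\pi w)\Big\{\beta(u)-\frac{t+i\pi}{1+e^{-t}}\Big\},$$
whose real part is $2\pi^2\partial_tg_t(w)$. So the right hand side does not depend on $t$. Letting $t\to-\infty$ when $w>0$, and $t\to\infty$ when $w<0$, we find that it equals, respectively,
$$
1+\frac{\sin^2\pi w}{\pi^2}\int_{-\infty}^ue^{sw}\{\beta(u)-\beta(s)\}\,ds
\quad\mbox{and}\quad
\frac{\sin^2\pi w}{\pi^2}\int_u^\infty e^{sw}\{\beta(s)-\beta(u)\}\,ds.
$$
Both integrals are positive. The case $w=0$ follows by continuity. \qed

The following theorem says that the lattice inversion formula, with a suitable endpoint, is correct to within one step.

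\begin{theorem}\label{compare}
Let $W\in\ZF(h)$ with $h<1$. For $w_-<y<w_+$, let $t_y$ be the unique real number with $\Im K(t_y+i\pi)=\pi y$, and put $G(y)=Eg_{t_y}(W-y)$. Then
$$P(W\ge y)\le G(y)\le P(W>y-1).$$
\end{theorem}

\pf The number $t_y$ exists and is unique by Lemma \ref{path}. Replacing $W$ by $W-y$, we may take $y=0$, so that $t_0+i\pi=\gamma(\pi)$. Let $\omega(\lambda)=M(\lambda-2\pi i)/M(\lambda)$. Taking expectations in Lemma \ref{major} gives, for every real $u$,
\begin{equation}\label{error}
P(W\ge0)\le G(0)-\frac1{2\pi^2}\Re\int_u^{\gamma(\pi)}(1-\omega(\lambda))\,M(\lambda)\{\beta(u)-\beta(\lambda)\}\,d\lambda.
\end{equation}
By part 1 of Lemma \ref{basic} with $\alpha=\pi$, we have $\Re(1-\omega)\ge0$ on $D$. For the first inequality it is therefore enough to find a real $u$, and a path in $D$ from $u$ to $\gamma(\pi)$, along which $M(\lambda)\{\beta(u)-\beta(\lambda)\}\,d\lambda$ is real and nonnegative.

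Let $f=\beta\circ\Lambda$, with $\Lambda$ as in Lemma \ref{lift}, and for $0\le s\le H$ let
$$Q(\xi,s)=\int_0^1\Re f(\xi+isv)\,dv.$$
By the Cauchy--Riemann equations, $\partial_\xi Q=s^{-1}\Im f(\xi+is)>0$ for $s>0$, while $\partial_\xi Q=f'(\xi)>0$ for $s=0$. Also $Q\to0$ as $\xi\to-\infty$ and $Q\to\infty$ as $\xi\to\infty$. Hence $c=Q(\Re\zeta_*,H)$ is positive, and the equation $Q(\xi(s),s)=c$ defines a continuously differentiable function $\xi(s)$ on $[0,H]$. The path $\zeta(s)=\xi(s)+is$ ends at $\zeta_*$. Put $u=\Lambda(\xi(0))$, so that $\beta(u)=c$.

Integrating first along the real axis and then vertically, we obtain
$$\Im\int_{\xi(0)}^{\zeta(s)}(c-f(\zeta))\,d\zeta=s\{c-Q(\xi(s),s)\}=0.$$
Thus $\rho(s)=\{c-f(\zeta(s))\}\zeta'(s)$ is real. For $s>0$,
$$1=\Im\zeta'(s)=\rho(s)\,\Im\frac1{c-f(\zeta(s))},$$
and the last factor is positive because $\Im f>0$. So $\rho(s)>0$. The path $\lambda(s)=\Lambda(\zeta(s))$ runs in $D$ from $u$ to $\gamma(\pi)$, and along it
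$$M(\lambda)\{\beta(u)-\beta(\lambda)\}\,d\lambda=\rho(s)\,ds.$$
By (\ref{error}), $P(W\ge0)\le G(0)$.

For the second inequality, note that by (\ref{gprop}) the derivative of $t\mapsto Eg_t(W)$ has the sign of $\sin\Im K(t+i\pi)$. This function therefore decreases on the interval where $-\pi<\Im K(t+i\pi)<0$, whose right endpoint is $t_0$.

If $w_-<-1$, the left endpoint is $t_{-1}$. The variable $-1-W$ has cumulant generating function $K(-\lambda)-\lambda$, whose imaginary part vanishes at $-t_{-1}+i\pi$. The first inequality applied to $-1-W$, together with (\ref{gprop}), gives
$$P(W\le-1)\le Eg_{-t_{-1}}(-1-W)=1-Eg_{t_{-1}}(W)\le1-G(0).$$

If $w_-\ge-1$, the interval is $(-\infty,t_0)$. By (\ref{gform}), $g_t(-1)=0$ and $|g_t(w)-1|\le e^{t(w+1)}$ for $w>-1$. Bounded convergence gives
$$G(0)\le\lim_{t\to-\infty}Eg_t(W)=P(W>-1),$$
which completes the proof. \qed

\section{Bounds in the Normal Approximation}

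It remains to compare $G$ with the normal tail.

\begin{proposition}\label{normal}
In the setting of Theorem \ref{compare}, $G(y)\ge1-\Phi(r(y))$ for $y\ne\mu$.
\end{proposition}

\pf Again take $y=0$. Write $r=r(0)$ and $\hat t=\gamma(0)$. Then $K'(\hat t)=0$, $K(\hat t)=-r^2/2$, and $r$ and $\hat t$ are nonzero and have the same sign.

By Lemma \ref{path}, the only nonreal points of $D$ at which $K$ is real lie on $\gamma$, and there $K<K(\hat t)$. So for $0<\Im\lambda\le\pi$ the function $2\{K(\lambda)-K(\hat t)\}$ omits $[0,\infty)$, and it has an analytic square root $V(\lambda)$ with $\Im V>0$. The real analytic function $\sgn(t-\hat t)\sqrt{2\{K(t)-K(\hat t)\}}$ has positive derivative. Its continuation thus has positive imaginary part just above the real axis, and agrees with $V$ there. In particular $V(0)=-r$.

The function $F(z)=V(\log z)$ maps the upper half plane into itself, and continues analytically across $(0,\infty)$ with real values. By Nevanlinna's representation (see [\ref{Don}], Chapter II), any such function has the form
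$$F(z)=b_0+b_1z+\int_{(-\infty,0]}\Big(\frac1{x-z}-\frac{x}{1+x^2}\Big)dm(x),$$
with $b_0$ real, $b_1\ge0$ and $m$ a positive measure. Hence
$$\frac{F(z)-F(1)}{z-1}=b_1+\int_{(-\infty,0]}\frac{dm(x)}{(z-x)(1-x)}$$
has nonpositive imaginary part when $\Im z>0$. With both arguments taken in $(0,\pi)$, this says that
\begin{equation}\label{args}
\arg(V(\lambda)+r)\le\arg(e^\lambda-1),\qquad0<\Im\lambda<\pi.
\end{equation}

Along $\gamma$ we have $V=iv$ and $M=e^{-(r^2+v^2)/2}$, where $v$ increases from $0$ to some $v_*$. Let $A(v)$ be the value of $\arg(e^\lambda-1)$ at the corresponding point of $\gamma$. Then $A(v_*)=\pi$, and we set $A(v)=\pi$ for $v>v_*$. Let $A_0(v)=\arg(r+iv)$. We have $A(0)=A_0(0)=\pi{\bf 1}(r<0)$, and $A\ge A_0$ by (\ref{args}).

By (\ref{gdef}), $G(0)=\pi^{-1}\Im\int_1^{\gamma(\pi)}M(\lambda)\,d\log(e^\lambda-1)$. Integrate along the real axis to $\hat t$, passing above $0$ if $\hat t<0$, and then along $\gamma$. This gives
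$$G(0)={\bf 1}(r<0)+\frac1\pi\int_0^\infty e^{-(r^2+v^2)/2}\,dA(v).$$
With $A_0$ in place of $A$ the right hand side is $1-\Phi(r)$, by the classical identity
$$\frac1\pi\int_0^\infty e^{-(r^2+v^2)/2}\frac{|r|\,dv}{r^2+v^2}=1-\Phi(|r|),$$
which is checked by substituting $v=|r|s$ and differentiating in $|r|$. Integration by parts now yields
$$G(0)-\{1-\Phi(r)\}=\frac1\pi\int_0^\infty ve^{-(r^2+v^2)/2}\{A(v)-A_0(v)\}\,dv,$$
which is nonnegative. \qed

We can now prove the main result. Let $q(z)=\sup\{y:r(y)\le z\}$ be the nondecreasing inverse of $r$.

\begin{theorem}\label{main}
Let $h>0$ and $W\in\ZF(h)$. Then for every real $x$,
$$\Phi(r(x-h))\le P(W<x)\le P(W\le x)\le\Phi(r(x+h)).$$
Consequently, when $W$ is realized as a nondecreasing function of $Z$,
\begin{equation}\label{couple}
|W-q(Z)|\le h\quad\mbox{almost surely.}
\end{equation}
The shift $h$ cannot be replaced by $ch$ for any $c<1$, even among variables of arbitrarily large variance.
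\end{theorem}

\pf The lower bound is the upper bound applied to $-W$, so it suffices to show that $P(W>x)\ge1-\Phi(r(x+h))$. This is trivial if $x<w_-$ or $x+h>w_+$. If $x+h=w_+$, then
$$P(W>x)\ge P(W=w_+)=e^{-I(w_+)}\ge1-\Phi(r(w_+)).$$
In the remaining case $x+h$ lies in $(w_-,w_+)$, where $r$ is continuous. Take $h'>h$ so close to $h$ that $x+h'<w_+$ and $x+h'\ne\mu$. Since $W/h'\in\ZF(h/h')$, Theorem \ref{compare} and Proposition \ref{normal} apply to $W/h'$ with $y=x/h'+1$. They give $P(W>x)\ge1-\Phi(r(x+h'))$. Now let $h'\downarrow h$.

If $q(z)>y$ then $z\ge r(y)$, so $P(q(Z)>y)\le1-\Phi(r(y))\le P(W+h>y)$. Likewise $P(q(Z)<y)\le\Phi(r(y))\le P(W-h<y)$. Stochastically ordered nondecreasing functions of $Z$ are ordered almost surely, and (\ref{couple}) follows.

For the last claim take $h=1$ and $0<c<1$. Let $W$ be the sum of $n$ fair Bernoulli variables and one Bernoulli variable with mean $p$, all independent. Then $P(W>n)=2^{-n}p$. Fix $n$ and let $p\to0$. Convexity and the bound $I(y)\le-\log P(W=y)$ give
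$$I(n+c)\le(1-c)I(n)+cI(n+1)\le c\log(1/p)+O(1).$$
Hence $1-\Phi(r(n+c))\ge p^{c+o(1)}$, which exceeds $P(W>n)$ for small $p$. \qed

The growth condition in Definition \ref{def} is also needed as stated. For $h'>h$, let $W$ be $h'$ times a Poisson variable with mean $p$. Then $M$ has no zeros at all and $K(t)=O(e^{h'|t|})$. Yet as $p\to0$ we have $P(W>0)\le p$, while $1-\Phi(r(h))=p^{h/h'+o(1)}$.

When only the mean and variance of $W$ are known, $r$ can be bounded by means of (\ref{rep}).

\begin{corollary}\label{explicit}
Let $W\in\ZF(h)$ be coupled with $Z$ as in (\ref{couple}), and let $b(u)=(1+u)\log(1+u)-u$.
\begin{enumerate}
\item For $y\ge0$, and in the second inequality for $0\le y<\sigma^2/h$,
\begin{align*}
P(W\ge\mu+y+h)&\le1-\Phi\Big(\frac\sigma h\sqrt{2b(hy/\sigma^2)}\Big),\\
P(W>\mu+y-h)&\ge1-\Phi\Big(\frac\sigma h\sqrt{2b(-hy/\sigma^2)}\Big).
\end{align*}
\item $|W-\mu-\sigma Z|\le h(1+Z^2/4)$.
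\item If $E(W-\mu)^3=0$, then
$$|W-\mu-\sigma Z|\le h\Big(1+\min\Big\{\frac{Z^2}8,\frac{h|Z|^3}{24\sigma}\Big\}\Big).$$
\item $\sup_x|P(W\le\mu+\sigma x)-\Phi(x)|\le0.71\,h/\sigma$.
\end{enumerate}
\end{corollary}

\pf Take $h=1$ and $\mu=0$. From (\ref{rep}),
\begin{equation}\label{second}
K''(t)=\sigma^2\int_0^1\frac{e^t\,d\nu_0(p)}{(1-p+pe^t)^2},\qquad EW^3=\sigma^2\int_0^1(1-2p)\,d\nu_0(p).
\end{equation}
\begin{enumerate}
\item For $t\ge0$ the first integrand lies between $e^{-t}$ and $e^t$, so
\begin{equation}\label{poisson}
\sigma^2(e^{-t}-1+t)\le K(t)\le\sigma^2(e^t-1-t).
\end{equation}
Hence $\sigma^2b(y/\sigma^2)\le I(y)\le\sigma^2b(-y/\sigma^2)$ in the stated ranges. Apply Theorem \ref{main}.

\item For $z>0$ we have $q(z)=\inf_{t>0}\{K(t)+z^2/2\}/t$. Suppose that for some $c>0$,
\begin{equation}\label{bern}
K(t)\ge\frac{\sigma^2t^2}{2(1+ct)}\quad(t>0),\qquad K(t)\le\frac{\sigma^2t^2}{2(1-ct)}\quad(0<t<1/c).
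\end{equation}
Choosing $t=z/(\sigma+cz)$ gives $q(z)\le\sigma z+cz^2/2$. For any $t>0$, with $s=t/(1+ct)$,
$$\frac{K(t)+z^2/2}{t}\ge\frac{\sigma^2s}2+\frac{z^2}{2s}-\frac{cz^2}2\ge\sigma z-\frac{cz^2}2.$$
Thus $|q(z)-\sigma z|\le cz^2/2$. Now (\ref{poisson}) implies (\ref{bern}) with $c=1/2$, because $e^{-t}\ge(2-t)/(2+t)$ and $k!\ge2^{k-1}$. Negative $z$ are handled by passing to $-W$, and (\ref{couple}) gives the claim.

\item Here $\nu_0$ has mean $1/2$. The first integrand in (\ref{second}) is convex in $p$, so $\sigma^2\cosh^{-2}(t/2)\le K''(t)\le\sigma^2\cosh t$, and
\begin{equation}\label{symm}
4\sigma^2\log\cosh(t/2)\le K(t)\le\sigma^2(\cosh t-1).
\end{equation}
This implies (\ref{bern}) with $c=1/4$. For the lower bound, $\log\cosh u\ge u^2/(2+u)$ for $u\ge0$ follows on differentiating, since $(2+u)^2\le2e^{2u}+2$. For the upper bound, compare power series, using $t^2/12\le t/4+t^2/16$ for $0<t<4$ and $2/(2j+2)!\le16^{-j}$ for $j\ge2$. This gives the term $Z^2/8$.

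For the cubic term let $z>0$, and take $t=2u$ with $\sinh u=z/(2\sigma)$. Then $K(t)\le z^2/2$, and
$$q(z)\le\sigma z\,\frac{\sinh u}u\le\sigma z\Big(1+\frac{\sinh^2u}6\Big)=\sigma z+\frac{z^3}{24\sigma}.$$
With $\epsilon=y/(2\sigma^2)\in[0,1)$, the Legendre transform of the left side of (\ref{symm}) has second derivative $1/\{\sigma^2(1-\epsilon^2)\}$ in $y$. This is at most the second derivative of $2\sigma^2\arcsin^2\epsilon$. Hence $r(y)\le2\sigma\arcsin\epsilon$, and
$$q(z)\ge2\sigma^2\sin\frac z{2\sigma}\ge\sigma z-\frac{z^3}{24\sigma}.$$

\item Let $\tau=1/\sigma$ and $\psi(z)=z+\tau z^2/4$, which increases from $-1/\tau$ on $z\ge-2/\tau$. Suppose $x-\tau=\psi(z)$ with $z\ge-2/\tau$. Since $q$ is nondecreasing and $q(z)\le\sigma\psi(z)$, (\ref{couple}) gives $P(W\le\sigma x)\ge\Phi(z)$. Every point between $z$ and $\psi(z)$ has modulus at least $|z|/2$, so
$$\Phi(x)-P(W\le\sigma x)\le\tau\varphi(0)+\frac{\tau z^2}4\varphi(z/2)\le\tau\varphi(0)(1+2/e).$$
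If instead $x-\tau<-1/\tau$, then
$$\Phi(x)\le\tau\varphi(0)+\tfrac12e^{-1/(2\tau^2)}\le\tau\{\varphi(0)+1/(2\sqrt e)\}.$$
Both bounds are less than $0.71\tau$. The opposite inequality follows by passing to $-W$. \qed
\end{enumerate}

For the symmetric binomial, the bound $1+Z^2/8$ in part 3 is Tusn\'ady's inequality. Part 4 with $h=\pi/\delta$ is the sector theorem of [\ref{MS}] with $C=2.24$. Unlike the shift in Theorem \ref{main}, the constants in the corollary are not claimed to be optimal.

\section{Application: Sampling without replacement}

Let $a_1,\ldots,a_N$ be real numbers, not all equal, and let
$$h=\max_ja_j-\min_ja_j.$$
A design of size $n$ is a random $n$-element subset ${\cal S}$ of $\{1,\ldots,N\}$. Following Borcea, Br\"and\'en and Liggett [\ref{BBL}], it is called strongly Rayleigh if
$$\Pi(z_1,\ldots,z_N)=E\prod_{j\in{\cal S}}z_j$$
does not vanish when every $z_j$ has positive imaginary part.

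Simple random sampling has this property. Indeed, $\Pi$ is then a multiple of the elementary symmetric polynomial of degree $n$, and hence of the $(N-n)$th derivative of $\prod_j(x+z_j)$ at $x=0$. By the Gauss--Lucas theorem, all zeros of that derivative lie in the open lower half plane. Multiplying the $z_j$ by positive weights covers conditional Poisson sampling. Further examples are Sampford and pivotal sampling [\ref{BJ}], determinantal measures of projections, which include uniform spanning trees, and the symmetric exclusion process started from a fixed configuration [\ref{BBL}].

\begin{theorem}\label{srs}
Let ${\cal S}$ be a simple random sample of size $0<n<N$, or any strongly Rayleigh design, and suppose that $W=\sum_{j\in{\cal S}}a_j$ is not constant. Then $W\in\ZF(h)$. In particular Corollary \ref{explicit} applies, and for every real $x$,
\begin{equation}\label{pvalue}
1-\Phi(r(x+h))\le P(W>x)\le P(W\ge x)\le1-\Phi(r(x-h)).
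\end{equation}
Already for simple random sampling, $h$ cannot be replaced in (\ref{pvalue}) by $ch$ with $c<1$.
\end{theorem}

\pf We have $M(\lambda)=\Pi(e^{\lambda a_1},\ldots,e^{\lambda a_N})$. If $|\Im\lambda|<\pi/h$, the arguments $a_j\Im\lambda$ lie in an interval of length less than $\pi$. A common rotation then places all the $e^{\lambda a_j}$ in the upper half plane, and $M(\lambda)\ne0$ because $\Pi$ is homogeneous. (For integer $a_j$ this kind of observation is due to Ghosh, Liggett and Pemantle; see [\ref{MS}].) Now apply Theorem \ref{main}. For the last claim take $n=1$ and the population $1,0,\ldots,0$. Then $W$ is Bernoulli with mean $1/N$, and the example in the proof of Theorem \ref{main} applies as $N\to\infty$. \qed

For simple random sampling, (\ref{pvalue}) encloses the exact one sided $p$-value of the two sample permutation test, for any data and however small that value may be. Each evaluation of $M$ takes $O(nN)$ arithmetic operations, by the usual recursion for elementary symmetric polynomials. Since $\ZF(h)$ is closed under independent sums, the same bounds hold for stratified samples, with $h$ the largest range within a stratum.

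We close by returning to the setting of [\ref{GR}], where $\sum_ja_j=\sum_ja_j^3=0$. Then $EW=EW^3=0$ and
$$\sigma^2=\frac{n(N-n)}{N(N-1)}\sum_{j=1}^Na_j^2.$$
Part 3 of Corollary \ref{explicit} gives a coupling with
$$\Big|\frac W\sigma-Z\Big|\le\frac h\sigma+\Big(\frac h\sigma\Big)^2\frac{|Z|^3}{24}\quad\mbox{almost surely.}$$
If $n/N$ is bounded away from $1$ and the range of the population is comparable to its standard deviation, then $h/\sigma$ is of order $n^{-1/2}$. The first term is the size of one step of the sum, and allows for the lattice effect noted in [\ref{GR}]. What remains is of order $1/n$, as it is there for smooth test functions.

\section*{Bibliography}
\begin{enumerate}
\item\label{AD} Alfers, D. and Dinges, H. (1984). A normal approximation for beta and gamma tail probabilities. {\sl Z. Wahrsch. Verw. Gebiete} {\bf 65}, 399--420.

\item\label{BBL} Borcea, J., Br\"and\'en, P. and Liggett, T.M. (2009). Negative dependence and the geometry of polynomials. {\sl J. Amer. Math. Soc.} {\bf 22}, 521--567.

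\item\label{BJ} Br\"and\'en, P. and Jonasson, J. (2012). Negative dependence in sampling. {\sl Scand. J. Statist.} {\bf 39}, 830--838.

\item\label{BM} Bretagnolle, J. and Massart, P. (1989). Hungarian constructions from the nonasymptotic viewpoint. {\sl Ann. Probab.} {\bf 17}, 239--256.

\item\label{CFS} Chen, L.H.Y., Fang, X. and Shao, Q.-M. (2013). From Stein identities to moderate deviations. {\sl Ann. Probab.} {\bf 41}, 262--293.

\item\label{Don} Donoghue, W.F. (1974). {\sl Monotone Matrix Functions and Analytic Continuation.} Springer.

\item\label{EF} Eremenko, A. and Fryntov, A. (2021). Stability in the Marcinkiewicz theorem. arXiv:2106.14078.

\item\label{G} Goldstein, L. (2005). Berry--Esseen bounds for combinatorial central limit theorems and pattern occurrences, using zero and size biasing. {\sl J. Appl. Probab.} {\bf 42}, 661--683.

\item\label{GR} Goldstein, L. and Reinert, G. (1997). Stein's method and the zero bias transformation with application to simple random sampling. {\sl Ann. Appl. Probab.} {\bf 7}, 935--952.

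\item\label{GV} Graham, S.W. and Vaaler, J.D. (1981). A class of extremal functions for the Fourier transform. {\sl Trans. Amer. Math. Soc.} {\bf 265}, 283--302.

\item\label{H} Harremo\"es, P. (2016). Bounds on tail probabilities in exponential families. arXiv:1601.05179.

\item\label{HRW} Hu, Z., Robinson, J. and Wang, Q. (2012). Tail approximations for samples from a finite population with applications to permutation tests. {\sl ESAIM Probab. Stat.} {\bf 16}, 425--435.

\item\label{LR} Lugannani, R. and Rice, S. (1980). Saddle point approximation for the distribution of the sum of independent random variables. {\sl Adv. Appl. Probab.} {\bf 12}, 475--490.

\item\label{MS} Michelen, M. and Sahasrabudhe, J. (2019). Central limit theorems and the geometry of polynomials. arXiv:1908.09020.

\item\label{Rob} Robertson, M.S. (1935). On the coefficients of a typically-real function. {\sl Bull. Amer. Math. Soc.} {\bf 41}, 565--572.

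\item\label{R} Robinson, J. (1977). Large deviation probabilities for samples from a finite population. {\sl Ann. Probab.} {\bf 5}, 913--925.

\item\label{T} Talagrand, M. (1995). The missing factor in Hoeffding's inequalities. {\sl Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 31}, 689--702.

\item\label{ZS} Zubkov, A.M. and Serov, A.A. (2013). A complete proof of universal inequalities for the distribution function of the binomial law. {\sl Theory Probab. Appl.} {\bf 57}, 539--544. arXiv:1207.3838.
\end{enumerate}
\end{document}
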